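\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}{Remark}[section]
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphprop}[alphthm]{Proposition}
\newtheorem{alphlemma}[alphthm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Calder\'on's problem in $W^{1,n}$]{Uniqueness in Calder\'on's problem
for conductivities in $W^{1,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Brown's conjecture asserts that a conductivity in $W^{1,n}(\Omega)$,
$\Omega \subset \R^n$, is determined by its Dirichlet-to-Neumann map. Haberman
proved it for $n=3,4$. We show that the Kakeya maximal estimate in $\R^n$
implies Brown's conjecture in $\R^n$, with no loss of regularity. Together with
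the recently announced solution of the restriction conjecture, this settles
Brown's conjecture in every dimension. From published Kakeya estimates alone, we
obtain uniqueness in a new scale-invariant class for each $n \geq 5$, for
conductivities that agree near the boundary. The proof treats the potential as a
weight in a Fourier restriction estimate.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega \subset \R^n$ be a bounded Lipschitz domain, and let $\gamma$ be a
\emph{conductivity} on $\Omega$, that is, a measurable function bounded above
and below by positive constants. The Dirichlet-to-Neumann map $\Lambda_\gamma$
sends $g \in H^{1/2}(\partial\Omega)$ to the conormal derivative of the solution
$u \in H^1(\Omega)$ of
\[
\dv(\gamma \nabla u)=0, \qquad u|_{\partial\Omega}=g.
\]
Calder\'on \cite{calderon} asked whether
\begin{equation}
\label{unique}
\Lambda_{\gamma_1}=\Lambda_{\gamma_2} \quad \Longrightarrow \quad
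\gamma_1=\gamma_2 .
\end{equation}
In the plane this is always true \cite{ap}. For $n \geq 3$, a central problem is
to decide how much regularity \eqref{unique} requires. Brown's conjecture (see
\cite{bt,haberman}) says that $\gamma_1,\gamma_2 \in W^{1,n}(\Omega)$ is enough.
This is the scale-invariant Sobolev space with one derivative, and its members
need not be continuous.

Sylvester and Uhlmann \cite{su} proved \eqref{unique} for smooth conductivities,
and the requirement was lowered to about $3/2$ derivatives in
\cite{brown96,bt}. Haberman and Tataru \cite{ht} reached $C^1$, and Caro and
Rogers \cite{cr} reached the Lipschitz class. Haberman \cite{haberman} proved
Brown's conjecture for $n=3,4$. For $n \geq 5$, his results were improved in
\cite{hkl} and \cite{pv} by means of bilinear restriction theory. The best range
known to us in these dimensions, for unbounded gradients, is $W^{s,p}$ with
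\begin{equation}
\label{currentrange}
n \leq p < \infty \qquad \text{and} \qquad s > 1+\frac{n-5}{2p} .
\end{equation}

We prove that the Kakeya maximal estimate in $\R^n$ allows one to replace
\eqref{currentrange} by $p=n$ and $s=1$. That estimate is a consequence of the
restriction conjecture, a proof of which in all dimensions has recently been
announced \cite{oai:ext} (see also \cite{chung,oai:ls}). Our solution of Brown's
conjecture for $n \geq 5$ depends on this announcement. The implication itself
does not, and it also produces new uniqueness theorems from published Kakeya
estimates.

We end this section by describing two devices. The first resembles, and the
second loosely follows, a step in Shayya's
work on weighted restriction estimates \cite{shayya22,shayya17}.

In the method of \cite{ht,haberman}, everything comes down to bounding
$\int F u \bar v \, dx$. Here $F$ is a piece of $\Delta \log \gamma$, and
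$\widehat u$ and $\widehat v$ are supported near a large sphere in a hyperplane
$e^\perp$. The direction $e$ is at our disposal, so a bound on average over $e$
is sufficient. We regard $F$ as the weight in a restriction estimate.

The first device is localization: one replaces the weight by its averages over
the sets on which the waves are essentially constant, in a way that loses no
power under rescaling. In our setting these sets are segments parallel to $e$.
(Haberman \cite{haberman} already exploits this directional averaging, and
measures it in $L^r$ for finite $r$.) We measure the localized weight $F_e$ in
$L^\infty$, by the Kakeya maximal function. This alone misses $W^{1,n}$, because
the Kakeya estimate carries a factor $R^\epsilon$, and Besicovitch sets show that
some loss is unavoidable.

The second device repairs the loss. In \cite{shayya22}, H\"older's inequality
combines a weighted bound that comes from decoupling with C\'ordoba's
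orthogonality estimate. Here decoupling reduces matters to averages of
$|F_e|^{n/2}$ over tubes in $e^\perp$, and H\"older's inequality splits such an
average into an $L^\infty$ factor and an $L^2$ factor. In the $L^2$ factor we can
use orthogonality. A frequency $\eta$ of $F$ survives the localization only if
$e$ is almost perpendicular to $\eta$, whereas the waves that interact with
$\eta$ travel transversally to $\eta^\perp$. A tube therefore samples that
frequency in many disjoint slabs, and this gains a power of $R$.

\section{Results}

For $0<b\leq L$ and $e \in \Sph^{n-1}$, let $K_{L,b}F(e)$ be the supremum of the
averages of $|F|$ over all tubes of length $L$, radius $b$, and direction $e$. We
say that $\mathbf K(p,\sigma)$ holds in $\R^n$ if, for every $\epsilon>0$,
\begin{equation}
\label{kakeya}
\| K_{L,b} F \|_{L^p(\Sph^{n-1})} \leq C_\epsilon \, L^{-n/p}
(L/b)^{\sigma+\epsilon} \| F \|_{L^p(\R^n)} .
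\end{equation}
By scaling, it is enough to know this for $L=1$. Testing on balls shows that
$\mathbf K(p,\sigma)$ forces
\begin{equation}
\label{sigmarange}
\sigma \geq 0 \qquad \text{and} \qquad \frac np-\sigma \leq 1 .
\end{equation}
The Kakeya maximal conjecture is the statement $\mathbf K(n,0)$. We write
$W^{s,p}$ for the Bessel potential spaces.

The following two theorems describe what was known about \eqref{unique} for
conductivities with unbounded gradient.

\begin{alphthm}[\cite{haberman}]
\label{thmhab}
If $n=3$ or $4$, then \eqref{unique} holds for conductivities in
$W^{1,n}(\Omega)$.
\end{alphthm}

\begin{alphthm}[\cite{pv}]
\label{thmpv}
Suppose $n \geq 5$ and \eqref{currentrange} holds. Then \eqref{unique} holds for
conductivities in $W^{s,p}(\Omega)$ that agree near $\partial\Omega$.
\end{alphthm}

The boundary hypothesis in \cite{pv} is weaker than the one stated here. Only
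the interior regularity concerns us.

The next two theorems supply the Kakeya estimates. The first is published. Its
case $p>p_0$ follows from the case $p=p_0$ by interpolation with $L^\infty$.

\begin{alphthm}[\cite{wolff95,kt}]
\label{thmkak}
Let $p_0=\max[(n+2)/2,(4n+3)/7]$. Then $\mathbf K(p,(n-p_0)/p)$ holds in $\R^n$
for all $p \geq p_0$.
\end{alphthm}

\begin{alphthm}[announced in \cite{oai:ext}; see also \cite{chung}]
\label{thmann}
For $n \geq 3$ and $r>2n/(n-1)$, the extension operator of $\Sph^{n-1}$ is
bounded from $L^r(\Sph^{n-1})$ to $L^r(\R^n)$. Consequently, $\mathbf K(n,0)$
holds in $\R^n$.
\end{alphthm}

The passage from restriction to Kakeya is classical; see
\cite{bourgain,wolff99}. The local smoothing theorem announced in \cite{oai:ls}
also implies $\mathbf K(n,0)$. We have not checked these preprints, and we use
Theorem \ref{thmann} only in part (i) of Corollary \ref{corbrown}.

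For $\tau \geq 1$ and $e \in \Sph^{n-1}$, define
\[
m_{\tau,e}(\xi)=\tau+\big| |\xi|^2-\tau^2 \big|+\tau |\xi\cdot e|,
\qquad \| u \|_{\tau,e}=\| m_{\tau,e}^{1/2} \, \widehat u \|_{L^2}.
\]
This is an equivalent norm on $H^1(\R^n)$. For a distribution $q$, let
\[
N_{\tau,e}(q)=\sup \big\{ |\langle q,u\bar v\rangle| :
\| u \|_{\tau,e} \leq 1, \ \| v \|_{\tau,e} \leq 1 \big\}.
\]
Our main estimate is the following.

\begin{thm}
\label{main}
Suppose $n \geq 4$, $2<p<\infty$, $\sigma<1$, and $\mathbf K(p,\sigma)$ holds in
$\R^n$. Then
\[
\int_{\Sph^{n-1}} N_{\tau,e}(\dv f+h) \, de \lesssim
\| f \|_{W^{\sigma,p}}+\| f \|_{L^n}+\| h \|_{L^{n/2}}
\]
for all vector fields $f$ and functions $h$, uniformly in $\tau \geq 1$.
\end{thm}

It leads to the following uniqueness theorem.

\begin{thm}
\label{uniq}
Let $n,p,\sigma$ be as in Theorem \ref{main}, and let
$\gamma_1,\gamma_2 \in W^{1+\sigma,p}(\Omega)$ be conductivities. If $\sigma>0$,
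suppose also that they agree near $\partial\Omega$. Then \eqref{unique} holds.
\end{thm}

Combining this with Theorems \ref{thmhab}, \ref{thmkak}, and \ref{thmann} gives:

\begin{cor}
\label{corbrown}
{\rm (i)} Given Theorem \ref{thmann}, Brown's conjecture is true in every
dimension $n \geq 3$: \eqref{unique} holds for all conductivities in
$W^{1,n}(\Omega)$.

{\rm (ii)} Suppose $n \geq 5$ and $p_0 \leq p<\infty$. Then \eqref{unique} holds
for conductivities in $W^{1+(n-p_0)/p,\,p}(\Omega)$ that agree near
$\partial\Omega$.
\end{cor}

\begin{remark}
Part {\rm (ii)} rests on published results only. For $p=p_0$, it gives the
scale-invariant class $W^{n/p_0,p_0}$. This is strictly larger than the class
$W^{2,n/2}$ of Lavine and Nachman (see \cite{nachman}), and for $n \geq 5$ it is
not covered by Theorem \ref{thmpv}. For $p \geq n \geq 30$, part {\rm (ii)}
improves on Theorem \ref{thmpv}, since $3(n-1)/7<(n-5)/2$. Later Kakeya
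estimates, such as those of \cite{hrz}, can be inserted in the same way.
\end{remark}

Section 3 deduces Theorem \ref{uniq} from Theorem \ref{main}. Sections 4 and 5
prove Theorem \ref{main}.

\section{Proof of Theorem \ref{uniq}}

We follow the scheme of \cite{su,ht,haberman}. Suppose $\gamma$ is a
conductivity on $\R^n$ such that $\gamma-1$ is compactly supported and lies in
$W^{1,n}$. Its potential is
\[
q=\gamma^{-1/2}\Delta\gamma^{1/2}=\dv f+|f|^2, \qquad
f=\tfrac12 \nabla \log \gamma .
\]
By Sobolev embedding, $\langle q,v_1v_2\rangle$ is defined for
$v_1,v_2 \in H^1_{\rm loc}$. We use three standard facts.

\begin{alphprop}[\cite{brown01,brown96,bt,haberman}]
\label{standard}
Suppose $\gamma_1,\gamma_2 \in W^{1,n}(\Omega)$ are conductivities with
$\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$.

{\rm (i)} They have the same trace on $\partial\Omega$.

{\rm (ii)} Suppose they are extended to conductivities on $\R^n$ as above, which
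agree outside $\Omega$ and have potentials $q_1,q_2$. If
$v_j \in H^1_{\rm loc}(\R^n)$ solves $(-\Delta+q_j)v_j=0$, then
$\langle q_1-q_2,v_1v_2\rangle=0$.

{\rm (iii)} If, in addition, $q_1=q_2$, then $\gamma_1=\gamma_2$.
\end{alphprop}

Let $\gamma_1,\gamma_2$ be as in Theorem \ref{uniq}, with
$\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$. By \eqref{sigmarange}, they belong to
$W^{1,n}(\Omega)$. The zero extension of $\gamma_2-\gamma_1$ lies in
$W^{1+\sigma,p}(\R^n)$: this follows from part (i) if $\sigma=0$, and from our
hypothesis if $\sigma>0$.

Apply Stein's extension operator to $\gamma_1$, compose with a smooth function to
keep the values in a compact subinterval of $(0,\infty)$, and glue the result to
$1$ with a cutoff. Extend $\gamma_2$ by the same values outside $\Omega$. We are
now in the situation of part (ii), and each
$f_j=\frac12\nabla\log\gamma_j$ is a compactly supported element of
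$W^{\sigma,p} \cap L^n$.

If $g$ is a $C_0^\infty$ vector field, then $q^\circ=\dv g+|g|^2$ satisfies
$N_{\tau,e}(q^\circ) \lesssim \tau^{-1}\| q^\circ \|_{L^\infty}$, because
$m_{\tau,e} \geq \tau$. Approximating $f_j$ by such fields in
$W^{\sigma,p} \cap L^n$, and applying Theorem \ref{main} to $q_j-q^\circ$, we get
\begin{equation}
\label{small1}
\lim_{\tau \to \infty} \int_{\Sph^{n-1}} N_{\tau,e}(q_j) \, de=0 .
\end{equation}

Let $\zeta=\tau(e-ie')$ with $e,e'$ orthonormal. The operator
$\Delta_\zeta=\exp(-x\cdot\zeta)\,\Delta\,\exp(x\cdot\zeta)$ has the symbol
\[
P_\zeta(\xi)=(i\xi+\zeta)\cdot(i\xi+\zeta)
=-|\xi|^2+2\tau\,\xi\cdot e'+2i\tau\,\xi\cdot e .
\]
For $b=\pm1/2$, put
\[
\| u \|_{\dot X^b_\zeta}=\big\| |P_\zeta|^b \, \widehat u \big\|_{L^2}, \qquad
\| u \|_{X^b_\zeta}=\big\| (\tau+|P_\zeta|)^b \, \widehat u \big\|_{L^2}.
\]

\begin{alphlemma}[{\cite[Lemma 2.2]{ht}}]
\label{htlemma}
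If $\chi$ is a fixed Schwartz function, then
\[
\| \chi u \|_{X^{1/2}_\zeta} \lesssim \| u \|_{\dot X^{1/2}_\zeta}
\qquad \text{and} \qquad
\| \chi u \|_{\dot X^{-1/2}_\zeta} \lesssim \| u \|_{X^{-1/2}_\zeta},
\]
uniformly for large $\tau$.
\end{alphlemma}

We have $\tau+|P_\zeta(\xi+\tau e')| \sim m_{\tau,e}(\xi)$, and modulating $u$
and $v$ by the same frequency does not change $u\bar v$. So Lemma \ref{htlemma},
with $\chi=1$ near the support of $q_j$, gives
\begin{equation}
\label{bilinear}
|\langle q_j,u\bar v\rangle| \lesssim N_{\tau,e}(q_j) \,
\| u \|_{\dot X^{1/2}_\zeta} \| v \|_{\dot X^{1/2}_\zeta}.
\end{equation}
The operator $\Delta_\zeta^{-1}$ is an isometry from $\dot X^{-1/2}_\zeta$ to
$\dot X^{1/2}_\zeta$. Hence, if $N_{\tau,e}(q_j)$ is small, a Neumann series
solves $\Delta_\zeta\psi=q_j(1+\psi)$ with
\begin{equation}
\label{cgo}
\| \psi \|_{\dot X^{1/2}_\zeta} \lesssim \| q_j \|_{X^{-1/2}_\zeta}.
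\end{equation}
The function $\exp(x\cdot\zeta)(1+\psi)$ is then an $H^1_{\rm loc}$ solution of
$(-\Delta+q_j)v=0$.

Now let $(e,e')$ be a uniformly distributed orthonormal pair. Since $n \geq 4$,
the point $(\xi\cdot e,\xi\cdot e')/|\xi|$ has a bounded density in the unit
disc. Thus $\mathbb E\,|P_\zeta(\xi)|^{-1} \lesssim (\tau|\xi|)^{-1}$. Also,
$|P_\zeta(\xi)| \geq |\xi|^2/2$ when $|\xi| \geq 4\tau$. Since $q_j \in H^{-1}$,
dominated convergence shows that
\begin{equation}
\label{small2}
\mathbb E \, \| q_j \|_{X^{-1/2}_\zeta}^2 \lesssim
\int \frac{|\widehat{q_j}(\xi)|^2}{(1+|\xi|)(\tau+|\xi|)} \, d\xi
\longrightarrow 0 \qquad \text{as } \tau \to \infty .
\end{equation}

Fix $\kappa>0$ and a non-empty open set $\mathcal O \subset O(n)$. For a matrix
$U \in O(n)$ with columns $U_1,\ldots,U_n$, set $k=\kappa U_3$ and
\[
\zeta_\pm=\pm\tau U_1+i\Big( \frac k2 \mp \sqrt{\tau^2-\kappa^2/4} \; U_2 \Big),
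\]
so that $\zeta_++\zeta_-=ik$. If $U$ is distributed according to Haar measure,
then each $\zeta_\pm$ has the form $\tau(e-ie')$ with $(e,e')$ uniformly
distributed. By \eqref{small1} and \eqref{small2}, we can choose
$U=U(\tau) \in \mathcal O$ in such a way that
\[
\mathcal E=\sum_{j=1}^2 \Big( N_{\tau,U_1}(q_j)
+\| q_j \|_{X^{-1/2}_{\zeta_+}}+\| q_j \|_{X^{-1/2}_{\zeta_-}} \Big)
\longrightarrow 0 \qquad \text{as } \tau \to \infty.
\]
Note that $N_{\tau,-e}=N_{\tau,e}$. Let $\psi_+$ and $\psi_-$ be the functions
given by \eqref{cgo} for $(q_1,\zeta_+)$ and $(q_2,\zeta_-)$, and let
$\varphi_\pm$ be the complex conjugate of $\exp(ik\cdot x)\psi_\pm$. The identity
$P_{\zeta_\pm}(-\xi-k)=P_{\zeta_\mp}(\xi)$ shows that
\[
\| \varphi_\pm \|_{\dot X^{1/2}_{\zeta_\mp}}
=\| \psi_\pm \|_{\dot X^{1/2}_{\zeta_\pm}} \lesssim \mathcal E .
\]
With $q=q_1-q_2$, part (ii) of Proposition \ref{standard} reads
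\[
0=\langle q,\exp(ik\cdot x)\rangle+\langle q,\overline{\varphi_+}\rangle
+\langle q,\overline{\varphi_-}\rangle
+\langle q,\psi_+\overline{\varphi_-}\rangle .
\]
By Lemma \ref{htlemma} and \eqref{bilinear}, the last three terms are
$O(\mathcal E^2)$. Since $\widehat q$ is continuous, it vanishes somewhere in the
closure of $\{ -\kappa U_3 : U \in \mathcal O \}$. As $\kappa$ and $\mathcal O$
were arbitrary, $q=0$. Part (iii) of Proposition \ref{standard} finishes the
proof.

\section{Overview of the weighted restriction method}

From now on, $n,p,\sigma$ are as in Theorem \ref{main}, and $R_0$ is a large
constant. Implicit constants may depend on $n,p,\sigma$, and $\epsilon$. The
value of $\epsilon$ may change by a constant factor from line to line. We write
$2^*=2n/(n-2)$, so that $1/n+1/2^*+1/2=1$.

\subsection{The decomposition of the waves}

Let
\[
S_{\tau,e}=\{ \xi : \xi\cdot e=0, \ |\xi|=\tau \},
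\]
and let $d(\xi)$ be the distance from $\xi$ to $S_{\tau,e}$. Considering
$|\xi| \leq 2\tau$ and $|\xi|>2\tau$ separately, we find that
\begin{equation}
\label{msize}
m_{\tau,e} \sim (\tau+d)(1+d).
\end{equation}
For dyadic $\mu$ with $1 \leq \mu \leq \tau/R_0$, let $u_\mu$ be the Fourier
projection of $u$ to the set $\{ \mu/2<d\leq\mu \}$, or to $\{ d \leq 1 \}$ if
$\mu=1$. Put $u^\flat=\sum_\mu u_\mu$ and $u^\sharp=u-u^\flat$. The next lemma
comes from \cite{haberman}, where it is traced back to \cite{krs}.

\begin{alphlemma}
\label{pieces}
If $\| u \|_{\tau,e} \leq 1$, then
\[
\| u_\mu \|_{L^2} \lesssim (\tau\mu)^{-1/2}, \qquad
\| u_\mu \|_{L^{2^*}} \lesssim (\mu/\tau)^{1/n},
\]
and
\[
\tau \| u^\sharp \|_{L^2}+\| \nabla u^\sharp \|_{L^2}
+\| u^\sharp \|_{L^{2^*}}+\| u^\flat \|_{L^{2^*}}
+\tau^{-1} \| \nabla u^\flat \|_{L^{2^*}} \lesssim 1 .
\]
\end{alphlemma}

\begin{proof}
The first bound follows from \eqref{msize}. Suppose $\widehat w$ is supported in
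the $\delta$-neighborhood of $S_{1,e}$. The Stein--Tomas theorem on the
hyperplanes parallel to $e^\perp$, followed by Bernstein's inequality in the
direction $e$, gives
$\| w \|_{L^{2^*}} \lesssim \delta^{1/2}\delta^{1/n} \| w \|_{L^2}$. Taking
$\delta=\mu/\tau$ and rescaling proves the second bound. Summing it over $\mu$
and using Bernstein's inequality controls $u^\flat$. On the Fourier support of
$u^\sharp$ we have $m_{\tau,e}(\xi) \gtrsim \tau^2+|\xi|^2$, and Sobolev's
inequality gives the rest.
\end{proof}

\subsection{Localizing the weight}

Fix a Schwartz function $\phi$ on $\R$ such that $\widehat\phi=1$ on $[-2,2]$ and
$\widehat\phi=0$ outside $[-4,4]$. The localization of $F$ at scale $R$ in the
direction $e$ is
\[
F_e(x)=\frac1R \int F(x-se)\,\phi(s/R) \, ds .
\]

\begin{lemma}
\label{localize}
Suppose $0<b\leq R\leq L$, and $\widehat F$ is supported in $B(0,10/b)$.

{\rm (i)} We have $\| F_e \|_{L^\infty} \lesssim K_{R,b}F(e)$.

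{\rm (ii)} If $\widehat u$ is supported in $\{ |\xi\cdot e| \leq 1/L \}$, then
\[
\int |F_e| \, |u|^2 \, dx \lesssim K_{L,b}F(e) \, \| u \|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
We have $|F| \leq |F| * b^{-n}|\chi(\cdot/b)|$ for a fixed Schwartz function
$\chi$. Convolve this kernel with $L^{-1}|\phi(\cdot/L)|$ in the direction $e$.
The result is dominated by a sum $\sum_l c_l |P_l|^{-1} 1_{P_l}$, where
$\sum_l c_l \lesssim 1$ and the $P_l$ are tubes of length $L$, radius $b$, and
direction $e$. Therefore
\begin{equation}
\label{lineavg}
\sup_x \frac1L \int |F(x \pm se)| \, |\phi(s/L)| \, ds \lesssim K_{L,b}F(e).
\end{equation}
Taking $L=R$ proves (i). Since $|F_e|$ is dominated by an average of translates
of $|F|$, the bound \eqref{lineavg} remains true with $F_e$ on the left. In (ii),
the support hypothesis gives
\[
|u(x)|^2 \lesssim \frac1L \int |u(x-se)|^2 |\phi(s/L)| \, ds,
\]
and Fubini's theorem completes the proof.
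\end{proof}

\subsection{The weighted restriction estimate}

We work in a copy of $\R^{n-1}$. For a set $\Gamma$ of unit vectors and a bounded
function $H \geq 0$, let
\[
A_{R,\Gamma}(H)=\sup_T \big( \avg_T H^{n/2} \big)^{2/n},
\]
where $T$ runs over the tubes in $\R^{n-1}$ of length $R$ and radius $R^{1/2}$
whose direction lies in $\Gamma$. Carbery, Iliopoulou, and Wang derived the
following theorem from the refined decoupling theorem of \cite{giow}. We state it
in dimension $n-1$, where the exponent is $n/2$ and $|T|^{2/n} \sim R$.

\begin{alphthm}[{\cite[Theorem 4.1]{ciw}}]
\label{thmciw}
Suppose $g \in L^2(\Sph^{n-2})$ is supported in $\Gamma$, and $B$ is a ball of
radius $R \geq 1$. Then
\[
\int_B |\widehat{g\,d\omega}|^2 H \, dy \lesssim R^{1+\epsilon}
\big( A_{R,\Gamma}(H)+R^{-1}\| H \|_{L^\infty} \big) \| g \|_{L^2}^2 .
\]
\end{alphthm}

We need this in the following form. Suppose $w \in L^2(\R^{n-1})$ has Fourier
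support in the $1/R$-neighborhood of $\Sph^{n-2}$. Suppose also that $\Gamma$
contains every unit vector within $4/R$ of that support. Then
\begin{equation}
\label{ciwthick}
\int |w|^2 H \, dy \lesssim R^\epsilon
\big( A_{R,\Gamma}(H)+R^{-1}\| H \|_{L^\infty} \big) \| w \|_{L^2}^2 .
\end{equation}
To see this, cover $\R^{n-1}$ by boundedly overlapping balls $B$ of radius $R$.
Choose functions $\psi_B$ with $|\psi_B| \geq 1$ on $B$, Fourier support in
$B(0,1/R)$, and $\sum_B |\psi_B|^2 \lesssim 1$. Put
$g_t(\omega)=\widehat{\psi_B w}(t\omega)$. Polar coordinates and the
Cauchy--Schwarz inequality give
\[
|\psi_B w(y)|^2 \lesssim \frac1R \int_{|t-1| \leq 2/R}
|\widehat{g_t\,d\omega}(-ty)|^2 \, dt .
\]
Now apply Theorem \ref{thmciw} for each $t$, use Plancherel's theorem, and sum
over $B$.

\section{Proof of Theorem \ref{main}}

We first show that the $L^2$ averages of $F_e$ over tubes are smaller, by a power
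of $R$, than the Kakeya bound suggests. We then use \eqref{ciwthick} to pass this
gain to a pair of waves, and finally we sum over the decomposition of Subsection
4.1.

Throughout this section, $R \geq R_0$ and
\[
r=R^{1/2}, \qquad \rho=R^{-a}, \qquad a=\frac1{16n^2p} .
\]
In particular, $\rho^2 r \geq R^{1/4}$.

\subsection{Estimate on the tube averages}

Fix $\eta_0$ with $|\eta_0| \leq 9$, and let
\[
\Gamma=\{ \omega \in \Sph^{n-1} : \omega\cdot\eta_0 \geq \rho^2/6 \}.
\]
For a function $F$, define
\[
\mathcal A(e)=\sup_T \big( \avg_T |F_e|^2 \big)^{1/2}.
\]
Here $T$ runs over the $(n-1)$-dimensional tubes of length $R$ and radius $r$
that lie in a hyperplane parallel to $e^\perp$ and have direction in $\Gamma$. If
there are no such tubes, then $\mathcal A(e)=0$.

\begin{lemma}
\label{gain}
If $\widehat F$ is supported in $B(\eta_0,\rho^2/100)$, then
\[
\| \mathcal A \|_{L^p(\Sph^{n-1})} \lesssim
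R^{-1/(8p)} \, R^{\sigma-n/p+\epsilon} \, \| F \|_{L^p}.
\]
\end{lemma}

\begin{proof}
Write $F=\sum_\theta F_\theta$, using the translates of one smooth bump function
by the points $\eta_\theta \in r^{-1}\mathbb Z^n$. Thus $\widehat{F_\theta}$ is
supported in $B(\eta_\theta,C/r)$. We keep only those $\theta$ for which
$F_\theta \neq 0$. Since $R \geq R_0$, they satisfy
\begin{equation}
\label{transversal}
\omega\cdot\eta_\theta \geq \rho^2/8 \qquad \text{for all } \omega \in \Gamma .
\end{equation}
For fixed $x$, the numbers $F_\theta(x)$ are, up to normalization, the Fourier
coefficients of a periodic function. Parseval's identity therefore gives the
classical bound
$\sum_\theta |F_\theta|^2 \lesssim |F|^2 * r^{-n}(1+|\cdot|/r)^{-n-1}$. Since
$p>2$, it follows that
\begin{equation}
\label{square}
\Big\| \Big( \sum_\theta |F_\theta|^2 \Big)^{1/2} \Big\|_{L^p}
\lesssim \| F \|_{L^p}.
\end{equation}

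The localization $F_{\theta,e}$ of $F_\theta$ vanishes unless $\theta$ belongs to
\[
\Theta(e)=\{ \theta : |\eta_\theta\cdot e| \leq (C+4)/r \}.
\]
For $\theta \in \Theta(e)$, the orthogonal projections of the balls
$B(\eta_\theta,C/r)$ to $e^\perp$ have bounded overlap. Hence the $F_{\theta,e}$
are almost orthogonal on balls of radius $\sim r$ in each hyperplane parallel to
$e^\perp$. More precisely, there is a fixed Schwartz function $\psi$ such that
\[
\int_{y \in e^\perp, \, |y| \leq 3r} |F_e(x+y)|^2 dy \lesssim
\sum_{\theta \in \Theta(e)} \int_{e^\perp} |F_{\theta,e}(x+y)|^2
|\psi(y/r)|^2 dy .
\]
A tube of direction $\omega$ is covered by such balls with centers
$x+jr\omega$, where $j \in \mathbb Z$ and $|j| \leq r$. Consequently,
\begin{equation}
\label{discrete}
\mathcal A(e)^2 \lesssim \sup_{x \in \R^n, \, \omega \in \Gamma} \
\frac1r \sum_{|j| \leq r} \sum_{\theta \in \Theta(e)}
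|F_{\theta,e}(x+jr\omega)|^2 .
\end{equation}

Let $P_j=P_j(x,\omega,e)$ be the tube in $\R^n$ with center $x+jr\omega$, length
$R$, radius $r$, and direction $e$. For a sequence $G=(G_\theta)$ of non-negative
functions and $s \geq 1$, put
\[
\mathcal B_s G(e)=\sup_{x \in \R^n, \, \omega \in \Gamma}
\Big( \frac1r \sum_{|j| \leq r}
\big\| (\avg_{P_j} G_\theta)_{\theta \in \Theta(e)} \big\|_{\ell^s}^p
\Big)^{1/p}.
\]
We have $|F_\theta| \leq |F_\theta| * r^{-n}|\chi(\cdot/r)|$, where $\chi$ is a
Schwartz function that does not depend on $\theta$. As in the proof of Lemma
\ref{localize}, $|F_{\theta,e}(x+jr\omega)|$ is then dominated by a summable
combination of averages of $|F_\theta|$ over translates of $P_j$. The
coefficients and the translations are the same for all $\theta$ and $j$. So
\eqref{discrete}, Minkowski's inequality, and $p>2$ give
\begin{equation}
\label{AtoB}
\mathcal A(e) \lesssim \mathcal B_2 G(e), \qquad G_\theta=|F_\theta| .
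\end{equation}

We estimate $\mathcal B_1$ and $\mathcal B_p$ for an arbitrary sequence $G$. Let
$D=R^{\sigma-n/p+\epsilon}$. By \eqref{kakeya}, the operator $K_{R,r}$ has norm
$\lesssim D$. Since $\mathcal B_1 G \lesssim K_{R,r}(\sum_\theta G_\theta)$, we
have
\begin{equation}
\label{B1}
\| \mathcal B_1 G \|_{L^p} \lesssim D \, \| G \|_{L^p(\ell^1)} .
\end{equation}

The gain comes from $\mathcal B_p$. For each $\theta$, partition $\R^n$ into the
slabs
\[
Z_{\theta,l}=\{ z : lr \leq z\cdot\eta_\theta<(l+1)r \}, \qquad l \in \mathbb Z .
\]
Suppose $\theta \in \Theta(e)$. Then $z\cdot\eta_\theta$ varies by
$O(R/r+r)=O(r)$ on $P_j$, so each $P_j$ meets $O(1)$ slabs. By
\eqref{transversal}, the value of $z\cdot\eta_\theta$ at the center of $P_j$
increases by at least $\rho^2r/8$ when $j$ increases by $1$. So each slab meets
$O(\rho^{-2})$ of the tubes $P_j$. Hence, for all $x$ and all
$\omega \in \Gamma$,
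\[
\sum_{|j| \leq r} (\avg_{P_j} G_\theta)^p \lesssim
\rho^{-2} \sum_l K_{R,r}(G_\theta 1_{Z_{\theta,l}})(e)^p .
\]
We sum over $\theta$, integrate in $e$, and apply \eqref{kakeya} to each term.
For fixed $\theta$ the slabs are disjoint, and we obtain
\begin{equation}
\label{Bp}
\| \mathcal B_p G \|_{L^p} \lesssim (\rho^2 r)^{-1/p} D \,
\| G \|_{L^p(\ell^p)} .
\end{equation}

It remains to apply H\"older's inequality. Let $\vartheta=p/(2p-2) \in (0,1)$, so
that $1/2=(1-\vartheta)+\vartheta/p$. With $G_\theta=|F_\theta|$, write
$G_\theta=g\,b_\theta$ pointwise, where $g=\| G \|_{\ell^2}$ and
$\sum_\theta b_\theta^2=1$. Set
\[
G'_\theta=g\,b_\theta^2 \qquad \text{and} \qquad
G''_\theta=g\,b_\theta^{2/p}.
\]
Then $G_\theta=(G'_\theta)^{1-\vartheta}(G''_\theta)^\vartheta$ and
$\| G' \|_{\ell^1}=\| G'' \|_{\ell^p}=g$. H\"older's inequality on $P_j$, in
$\theta$, and in $j$ gives
\[
\mathcal B_2 G \leq (\mathcal B_1 G')^{1-\vartheta}
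(\mathcal B_p G'')^\vartheta .
\]
Combining this with \eqref{square}, \eqref{AtoB}, \eqref{B1}, and \eqref{Bp}, we
get
\[
\| \mathcal A \|_{L^p} \lesssim (\rho^2 r)^{-1/(2p-2)} D \, \| F \|_{L^p}.
\]
Since $\rho^2 r \geq R^{1/4}$, the lemma follows.
\end{proof}

\subsection{Estimate on a pair of waves}

For $R_0 \leq R \leq L$, let
\[
\mathcal N F(e)=\sup \Big| \int F u \bar v \, dx \Big| .
\]
The supremum is over all $u,v$ of $L^2$ norm at most $1$ such that $\widehat u$
is supported in the $1/L$-neighborhood of $S_{1,e}$ and $\widehat v$ is supported
in its $1/R$-neighborhood. Put
\[
M=L^\epsilon (LR)^{(\sigma-n/p)/2}.
\]

\begin{lemma}
\label{pair}
{\rm (i)} If $\widehat F$ is supported in $B(0,2\rho)$, then
$\| \mathcal N F \|_{L^p} \lesssim \rho^\sigma M \| F \|_{L^p}$.

{\rm (ii)} If $\widehat F$ is supported in $\{ \rho \leq |\eta| \leq 8 \}$, then
$\| \mathcal N F \|_{L^p} \lesssim \rho \, M \| F \|_{L^p}$.
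\end{lemma}

\begin{proof}
The Fourier transform of $u\bar v$ is supported in
$\{ |\eta\cdot e| \leq 2/R \}$, so we may replace $F$ by $F_e$ in the integral.
By the Cauchy--Schwarz inequality,
\begin{equation}
\label{cs}
\Big| \int F u \bar v \, dx \Big|^2 \leq
\int |F_e| \, |u|^2 dx \int |F_e| \, |v|^2 dx .
\end{equation}

(i) Lemma \ref{localize} with $b=1/\rho$ gives
$(\mathcal N F)^2 \lesssim K_{L,1/\rho}F \cdot K_{R,1/\rho}F$. Now use the
Cauchy--Schwarz inequality on $\Sph^{n-1}$ and \eqref{kakeya}.

(ii) A smooth partition of unity in frequency splits $F$ into $O(\rho^{-2n})$
pieces. Each piece has $L^p$ norm $\lesssim \| F \|_{L^p}$ and Fourier support in
a set
\[
B(\eta_0,\rho^2/100) \cap \{ |\eta| \geq \rho \}, \qquad |\eta_0| \leq 9 .
\]
Suppose for the moment that $F$ is one of these pieces.

A frequency $\xi$ of $v$ contributes to $\int F u\bar v$ only if $\xi-\eta$ is a
frequency of $u$ for some frequency $\eta$ of $F$. In that case,
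\[
2\,\xi\cdot\eta=|\eta|^2+|\xi|^2-|\xi-\eta|^2 \geq \rho^2-4/R \geq \rho^2/2,
\]
and so $\xi\cdot\eta_0 \geq \rho^2/5$. We may therefore assume that $\widehat v$
is supported in $\{ \xi\cdot\eta_0 \geq \rho^2/5 \}$.

Restrict $v$ to a hyperplane parallel to $e^\perp$. The restriction has Fourier
support in the $1/R$-neighborhood of the unit sphere of $e^\perp$, and every unit
vector within $4/R$ of this support lies in the set $\Gamma$ of Subsection 5.1.
So \eqref{ciwthick} applies on each such hyperplane, with $H=|F_e|$. Since
$n \geq 4$, for each of the tubes $T$ that occur there we have
\[
\big( \avg_T |F_e|^{n/2} \big)^{2/n} \leq
\| F_e \|_{L^\infty}^{1-4/n} \big( \avg_T |F_e|^2 \big)^{2/n}.
\]
Integrating over the hyperplanes and using part (i) of Lemma \ref{localize} with
$b=1$, we get $\int |F_e| |v|^2 dx \lesssim \mathcal W(e)$, where
\[
\mathcal W=R^\epsilon \Big( (K_{R,1}F)^{1-4/n} \mathcal A^{4/n}
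+R^{-1}K_{R,1}F \Big).
\]
By H\"older's inequality, \eqref{kakeya}, and Lemma \ref{gain},
\[
\| \mathcal W \|_{L^p} \lesssim R^{-1/(2np)} \, R^{\sigma-n/p+\epsilon} \,
\| F \|_{L^p}.
\]
For the first factor in \eqref{cs}, we use part (ii) of Lemma \ref{localize}.
Thus $(\mathcal N F)^2 \lesssim K_{L,1}F \cdot \mathcal W$, and another
application of \eqref{kakeya} yields
\[
\| \mathcal N F \|_{L^p} \lesssim R^{-1/(4np)} M \| F \|_{L^p}.
\]

Adding up the pieces costs a factor $\rho^{-2n}=R^{1/(8np)}$. Since
$R^{-1/(8np)} \leq \rho$, this proves (ii).
\end{proof}

\subsection{Estimate on $N_{\tau,e}$}

Let $\| u \|_{\tau,e}, \| v \|_{\tau,e} \leq 1$. Lemma \ref{pieces} and
H\"older's inequality give
$|\int h u\bar v| \lesssim \| h \|_{L^{n/2}}$. It remains to treat $\partial f$,
where $f$ is now a scalar function with
$\| f \|_{W^{\sigma,p}}+\| f \|_{L^n} \leq 1$ and $\partial$ is a partial
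derivative.

Consider first the terms that contain $u^\sharp$ or $v^\sharp$. By Lemma
\ref{pieces},
\begin{align*}
|\langle \partial f, u^\sharp \overline{v^\flat} \rangle|
& \leq \| \nabla u^\sharp \|_{L^2} \| v^\flat \|_{L^{2^*}}
+\| u^\sharp \|_{L^2} \| \nabla v^\flat \|_{L^{2^*}} \lesssim 1, \\
|\langle \partial f, u^\sharp \overline{v^\sharp} \rangle|
& \leq \| \nabla u^\sharp \|_{L^2} \| v^\sharp \|_{L^{2^*}}
+\| u^\sharp \|_{L^{2^*}} \| \nabla v^\sharp \|_{L^2} \lesssim 1 .
\end{align*}
The term with $u^\flat \overline{v^\sharp}$ is symmetric to the first of these.

For the remaining terms, let $J_{\mu,\nu}(e)$ be the supremum of
$|\langle \partial f,u_\mu \overline{v_\nu} \rangle|$ over all $u,v$ as above.
Taking complex conjugates, we may assume that $\mu \leq \nu$. Put
\[
L=\tau/\mu \qquad \text{and} \qquad R=\tau/\nu,
\]
so that $R_0 \leq R \leq L$. We bound $J_{\mu,\nu}$ in two ways.

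The product $u_\mu\overline{v_\nu}$ has Fourier support in $B(0,4\tau)$. So
Bernstein's inequality and Lemma \ref{pieces} give, for every $e$,
\begin{equation}
\label{firstbound}
J_{\mu,\nu}(e) \lesssim \tau \, (\mu/\tau)^{1/n} (\tau\nu)^{-1/2}
=R^{1/2} L^{-1/n}.
\end{equation}

For the second bound, let $\Pi_\lambda$ be a smooth Fourier cutoff that equals
$1$ on $B(0,\lambda)$ and vanishes outside $B(0,2\lambda)$. Since
$0 \leq \sigma<1$, we have
\[
\| \Pi_\lambda \partial f \|_{L^p} \lesssim \lambda^{1-\sigma}
\qquad \text{for } \lambda \geq 1 .
\]
In $J_{\mu,\nu}$ we may replace $\partial f$ by $\Pi_{4\tau}\partial f$. We split
this function and rescale, setting
\[
F_1(x)=(\Pi_{\rho\tau}\partial f)(x/\tau), \qquad
F_2(x)=\big( (\Pi_{4\tau}-\Pi_{\rho\tau})\partial f \big)(x/\tau).
\]
Since $\rho\tau \geq 1$,
\[
\| F_1 \|_{L^p} \lesssim \rho^{1-\sigma}\tau^{1-\sigma+n/p}
\qquad \text{and} \qquad
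\| F_2 \|_{L^p} \lesssim \tau^{1-\sigma+n/p}.
\]
After the same dilation, normalized in $L^2$, the functions $u_\mu$ and $v_\nu$
have the Fourier supports required in Subsection 5.2. Their $L^2$ norms are
controlled by Lemma \ref{pieces}, so
\[
J_{\mu,\nu} \lesssim \tau^{-1}(\mu\nu)^{-1/2}
(\mathcal N F_1+\mathcal N F_2).
\]
We apply part (i) of Lemma \ref{pair} to $F_1$ and part (ii) to $F_2$. Since
$LR=\tau^2/(\mu\nu)$, all the powers of $\tau$ cancel, and
\begin{equation}
\label{secondbound}
\int_{\Sph^{n-1}} J_{\mu,\nu} \, de \lesssim
\rho \, L^\epsilon (\mu\nu)^{(n/p-\sigma-1)/2} \leq R^{-a} L^\epsilon .
\end{equation}
The last step uses \eqref{sigmarange} and $\mu,\nu \geq 1$.

Finally, take the geometric mean of \eqref{firstbound} and \eqref{secondbound}
with weights $a$ and $1-a$, and choose $\epsilon=a/(2n)$. Since $a \leq 1/2$,
\[
\int_{\Sph^{n-1}} J_{\mu,\nu} \, de \lesssim
R^{a/2-a(1-a)} L^{\epsilon-a/n} \leq (\mu/\tau)^{a/(2n)}.
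\]
For each $\mu$, there are $O(\log(\tau/\mu))$ dyadic values of $\nu$ with
$\mu \leq \nu \leq \tau/R_0$. Hence
\[
\sum_{\mu \leq \nu} \int_{\Sph^{n-1}} J_{\mu,\nu} \, de \lesssim
\sum_{\mu \leq \tau/R_0} (\mu/\tau)^{a/(2n)} \log(\tau/\mu) \lesssim 1,
\]
uniformly in $\tau$. This completes the proof of Theorem \ref{main}.

\end{document}
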